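\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{pro}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newcommand{\R}{{\bf R}}
\newcommand{\C}{{\bf C}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\F}{\mathcal F}
\newcommand{\K}{\mathcal K}
\newcommand{\RR}{\mathcal R}
\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hess}{Hess}

\title{Hearing the Aharonov-Bohm fluxes and the shape of a planar domain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The energy levels of an electron in a planar domain with obstacles depend on the
magnetic fluxes hidden in the obstacles. We study the inverse question. For every
smooth bounded domain with at least two obstacles we prove that the spectrum
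determines almost every flux vector, up to a common sign and the symmetries of the
domain. We also prove that if two such domains are not congruent, then for almost
every flux vector in the first, no flux vector in the second gives the same
spectrum. The exceptional fluxes are zeros of a trigonometric polynomial.
No assumption is made on the shape of the obstacles or on the periodic rays.
\end{abstract}

\section{Introduction.}

Let $\Omega_0\subset\R^2$ be a bounded simply connected domain, and let
$\Omega_1,\dots,\Omega_m$ be simply connected domains, the obstacles, whose closures
are disjoint and lie in $\Omega_0$. Suppose that the curves $\Gamma_j=\partial\Omega_j$
are $C^\infty$. In $\Omega=\Omega_0\setminus\bigcup_{j=1}^m\overline\Omega_j$ consider
the eigenvalue problem
\begin{equation}\label{eq:1.1}
(-i\nabla-A(x))^2u=\lambda u,\qquad u|_{\partial\Omega}=0,
\end{equation}
where $A$ is real, smooth in $\overline\Omega$, and $\mbox{curl\,}A=0$.
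The gauge equivalence class of $A$ is given by the fluxes
\begin{equation}\label{eq:1.2}
\alpha_j=\int_{\Gamma_j}A\cdot dx\pmod{2\pi},\qquad 1\le j\le m,
\end{equation}
all curves being oriented counterclockwise. We denote by
$\mbox{Spec}(\Omega,\alpha)$ the sequence of eigenvalues of (\ref{eq:1.1}), with
multiplicities. Its dependence on $\alpha=(\alpha_1,\dots,\alpha_m)$ is the bound state
form of the effect of Aharonov and Bohm [AB] (the AB effect).

Complex conjugation shows that $\alpha$ and $-\alpha$ give the same spectrum, and a
Euclidean isometry does not change the spectrum either. Our purpose is to prove that for
almost all $\alpha$ there are no other coincidences.

Eskin [E] showed that the fluxes can be recovered, up to a sign, from the probability
densities of specially prepared solutions of the time-dependent equation, also when there
are several obstacles. Less is known when the only data are the energy levels.
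Helffer [H] proved that the lowest eigenvalue distinguishes the trivial gauge class from
all the others; see [HHOO] for the fluxes equal to $\pi$. Eskin and Ralston [ER] recovered
$\cos\alpha$ from a singularity of the wave trace, for one strictly convex obstacle in a
large disk. Their method needs a periodic ray of isolated length. In a general domain rays
that go around different obstacles may have equal lengths, and their contributions may cancel.
For closed surfaces, Colbois, Provenzano and Savo [CPS] determined the area and the
conformal class from the lowest eigenvalues for a countable family of known fluxes.
In our problem there is a single flux vector, and it is unknown.

For $\alpha=0$ the determination of $\Omega$ is the problem of Kac [K]. It has a
negative answer for domains with corners [GWW]. The results below are closer to the
theorem of Wolpert [W] that a generic hyperbolic surface is determined by its spectrum.
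However, here the domains are arbitrary, and only the flux is generic.

The paper is organized as follows. In \S 2 we show that isospectrality is an algebraic
relation between the points $e^{-i\alpha}$, and we extend it to complex fluxes. In \S 3 we
prove that the large components of this relation are linear in $\alpha$. In \S 4 we
prove that they come from isometries. This gives the following two theorems.

\begin{theorem}\label{theo:1.1}
Let $m\ge2$. There is a trigonometric polynomial $P\not\equiv0$, depending only on $\Omega$,
with the following property. If $P(\alpha)\ne0$, then
$\mbox{\rm Spec}(\Omega,\beta)=\mbox{\rm Spec}(\Omega,\alpha)$ if and only if $\beta$ is
obtained from $\alpha$ or from $-\alpha$, modulo $2\pi\Z^m$, by a permutation of the
obstacles induced by a Euclidean symmetry of $\Omega$.
\end{theorem}

Thus, in a domain without symmetries, the spectrum determines all $m$ fluxes up to one
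common sign, for all $\alpha$ outside a closed set of measure zero.
Theorem \ref{theo:1.1} is the case $\Omega'=\Omega$ of the next result.

\begin{theorem}\label{theo:1.2}
Let $\Omega,\Omega'$ be smooth bounded planar domains, and let $\Omega$ have $m\ge2$
obstacles. There is a trigonometric polynomial $P\not\equiv0$ such that, for
$P(\alpha)\neq0$ and any flux vector $\alpha'$ in $\Omega'$, the following are equivalent:

a) $\mbox{\rm Spec}(\Omega,\alpha)=\mbox{\rm Spec}(\Omega',\alpha')$;

b) there are a Euclidean isometry $f$ with $f(\Omega)=\Omega'$ and a sign $\epsilon=\pm1$
such that the flux in the obstacle $f(\Omega_j)$ equals $\epsilon\alpha_j$ modulo $2\pi$
for every $j$.
\end{theorem}

We do not know whether the exceptional set $P=0$ can be removed. Removing the point
$\alpha=0$ from it would solve the problem of Kac for these smooth domains. Note also
that $P$ depends on both domains, and that we treat neither one obstacle nor an
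additional electric potential.

Several tools of the proof are borrowed. Complex fluxes are the complex quasimomenta
of periodic spectral theory ([T], [ERT]; see [Ta] for their relation to the AB effect).
The expansion of the heat trace by homology classes is used in [KS].
Stationary phase at the zeros of a holomorphic form comes from the two-dimensional
inverse problems in [B], [GT], and the Torelli theorem was applied to magnetic spectra in [CPS].
The main new point is that, for a lattice of complex fluxes, zero is an eigenvalue with an
explicit eigenfunction, and that an isospectral correspondence has to preserve this lattice.

\section{The spectral AB effect}

Let $w_j$, $1\le j\le m$, be the harmonic function in $\Omega$ equal to 1 on $\Gamma_j$ and
to 0 on the rest of $\partial\Omega$. The matrix
$$
C_{jk}=\pi\int_\Omega\nabla w_j\cdot\nabla w_k\,dx
$$
is symmetric and positive definite. For $\nu\in\R^m$ put $\psi_\nu=\pi\sum\nu_jw_j$, and let
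$\varphi_\nu$ be a real multivalued function such that $\varphi_\nu+i\psi_\nu$ is holomorphic.
By Green's formula $\varphi_\nu$ increases by $(C\nu)_j$ along $\Gamma_j$. Extend
$\varphi_\nu,\psi_\nu$ linearly to $\nu\in\C^m$. The dot product on $\C^m$ will be bilinear.

For $\zeta=C\nu\in\C^m$ define
\begin{equation}\label{eq:2.1}
H(\zeta)=-(\nabla+\nabla\varphi_\nu)^2=-e^{-\varphi_\nu}\Delta e^{\varphi_\nu}
\end{equation}
with the Dirichlet condition. For $\zeta=-i\alpha$ this is the operator (\ref{eq:1.1}) in a
particular gauge. Up to similarity $H(\zeta)$ depends only on
$z=e^\zeta=(e^{\zeta_1},\dots,e^{\zeta_m})\in T=(\C\setminus0)^m$.
Objects related to $\Omega'$ will carry a prime.

Let $\F$ be the set of all $\zeta$ such that $\ker H(\zeta)\ne0$. It is the zero set of the
entire function $\det_3(H(\zeta)H(0)^{-1})$, where $\det_3$ is the regularized determinant
(see [S]). Since $e^{\varphi_n}\sin\psi_n=\im e^{\varphi_n+i\psi_n}$ is harmonic, and
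$\psi_n\in\pi\Z$ on $\partial\Omega$ for $n\in\Z^m$, we have
\begin{equation}\label{eq:2.2}
H(Cn)\sin\psi_n=0,\qquad Cn\in\F\qquad\mbox{for all } n\in\Z^m\setminus0 .
\end{equation}

Let $\tilde\Omega$ be the covering of $\Omega$ with the group $H_1(\Omega,\Z)=\Z^m$, and let
$k_t$ be its Dirichlet heat kernel. Then
\begin{equation}\label{eq:2.3}
\Tr e^{-tH(\zeta)}=\sum_{h\in\Z^m}Z_h(t)e^{h\cdot\zeta},\qquad
Z_h(t)=\int_\Omega k_t(x,hx)\,dx=Z_{-h}(t)>0 .
\end{equation}
Both sides are entire in $\zeta$, since $Z_h(t)$ has Gaussian decay in $h$. The terms with
$h\ne0$ are exponentially small as $t\to0$, so the constant term of the expansion of
(\ref{eq:2.3}) is $(1-m)/6$, as in the case $\zeta=0$ [MS]. Hence we may assume in
Theorem \ref{theo:1.2} that $\Omega'$ also has $m$ obstacles.

Let $\chi$ be an even function with $\hat\chi\in C_0^\infty(-L,L)$. For imaginary $\zeta$ put
$P_\chi(\zeta)=\Tr\chi(\sqrt{H(\zeta)})$. The Fourier coefficients of $P_\chi$ are given by
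(\ref{eq:2.3}), with $k_t$ replaced by the kernel of $\chi(\sqrt{-\Delta})$ on $\tilde\Omega$.
By the finite speed of propagation this kernel vanishes at distances larger than $L$.
Therefore $P_\chi$ is a Laurent polynomial in $z$ of degree $O(L)$. Define the algebraic set
$$
\RR=\{(z,z')\in T\times T:\ P_\chi(\zeta)=P'_\chi(\zeta')\ \mbox{for all }\chi\}.
$$
It contains all pairs $(e^{-i\alpha},e^{-i\alpha'})$ satisfying a).

\begin{pro}\label{pro:2.1}
If $(e^\zeta,e^{\zeta'})\in\RR$, then $H(\zeta)$ and $H'(\zeta')$ have the same heat trace and
the same eigenvalues, counted with algebraic multiplicities.
\end{pro}

{\bf Proof.}
Fix $t>0$. A partition of unity on the Fourier side gives
$e^{-t\lambda^2}=\sum_{k\ge0}\chi_k(\lambda)$, where $\hat\chi_k$ is supported in $[-k-1,k+1]$ and
each Schwartz seminorm of $\chi_k$ is $O(e^{-ck^2})$. Then $P_{\chi_k}=O(e^{-ck^2})$ for
imaginary $\zeta$, and by the bound on the degree
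$P_{\chi_k}(\zeta)=O(e^{-ck^2+c_1(k+1)|\re\zeta|})$ for all $\zeta$. So $\sum P_{\chi_k}$ is entire, and
it equals (\ref{eq:2.3}). Thus the heat traces coincide. By Lidskii's theorem their Laplace
transforms give $\sum(\lambda_j+\mu)^{-2}=\sum(\lambda_j'+\mu)^{-2}$ for large $\mu$.
It remains to compare the poles in $\mu$.
\qed

We call an irreducible component $Y$ of $\RR$ dominant if its projection to the first factor is
Zariski dense in $T$. We shall prove

\begin{pro}\label{pro:2.2}
Every dominant component has the form $Y=\{(e^\zeta,e^{M\zeta})\}$ with $M\in GL_m(\Z)$.
Moreover, there are an isometry and a sign for which b) holds with $\alpha'=M\alpha$, for all $\alpha$.
\end{pro}

This implies Theorem \ref{theo:1.2}. Indeed, the other components are finite in number, and their
projections lie in the zero set of one nonzero Laurent polynomial. Its restriction to
$z=e^{-i\alpha}$ is the required $P$. The implication from b) to a) is clear.

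\section{The proof of the linearity of dominant components}

\subsection{The double of the domain}

Let $X=\overline\Omega\cup J\Omega$ be the double of $\Omega$. It is a compact Riemann surface of genus
$m$ with an antiholomorphic involution $J$. The forms $\omega_\nu=d(\varphi_\nu+i\psi_\nu)$ extend
holomorphically to $X$, and every holomorphic form is one of them. Write
$\omega_\nu=\sum\nu_j\omega_j$ and $\omega^*_\nu=\sum\nu_j\bar\omega_j$. We have
\begin{equation}\label{eq:3.1}
J^*\omega_j=\bar\omega_j,\qquad \int_X\bar\omega_j\wedge\omega_k=4\pi iC_{jk}.
\end{equation}
The curves $\Gamma_j$ and the doubles of disjoint arcs joining $\Gamma_0$ to $\Gamma_j$ form a canonical
homology basis. The periods of $\omega_\nu$ in this basis are $(C\nu,2\pi i\nu)$. We put
$\psi_\nu(Jx)=-\psi_\nu(x)$ for $x\in\Omega$. Then $e^{i\psi_n}$ is smooth on $X$ for $n\in\Z^m$.

For $\delta\in\C^m$ let $N(\delta)$ be the space of $(1,0)$-forms on $X$ satisfying
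\begin{equation}\label{eq:3.2}
\db\eta+\tfrac12\omega^*_\delta\wedge\eta=0 .
\end{equation}
Locally these are holomorphic forms multiplied by a fixed nonvanishing smooth function.
The scalar equation $\db f+\frac12\omega_\delta^*f=0$ has a nonzero solution on $X$ exactly when
$\delta$ belongs to the lattice
$$
\Lambda=\Z^m+2\pi iC^{-1}\Z^m .
$$
By the Riemann-Roch theorem, $\dim N(\delta)=m-1$ for $\delta\notin\Lambda$. The space $N(0)$ consists of
the holomorphic forms. Since $i\db\psi_n=-\frac12\omega_n^*$, we have
$N(n+\delta)=e^{i\psi_n}N(\delta)$. Put
$$
B_n(\eta,\eta')=\frac i2\int_Xe^{2i\psi_n}\,\eta\wedge\overline{\eta'},\qquad n\in\Z^m .
$$

\begin{lemma}\label{lma:3.1}
The kernel of $H(C(n+\delta))$ embeds linearly in the space of all $\eta\in N(\delta)$ such that
$B_n(\eta,\eta')=0$ for every $\eta'\in N(-\bar\delta)$.
\end{lemma}

{\bf Proof.}
Let $\nu=n+\delta$ and $H(C\nu)v=0$. Extend $v$ to $X$ by $v\circ J=-v$. By the reflection principle
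$u=e^{\varphi_\nu}v$ is locally harmonic on $X$. Therefore
$\xi=e^{-\varphi_\nu}\partial u=\partial v+\frac12v\omega_\nu$ belongs to $N(\nu)$. If $\xi=0$, then $u$
is antiholomorphic and vanishes on $\partial\Omega$, so $v=0$. For $\xi'\in N(-\bar\nu)$ we have
$\partial\overline{\xi'}=\frac12\omega_\nu\wedge\overline{\xi'}$, and integration by parts gives
$\int_X\xi\wedge\overline{\xi'}=0$. Now write $\xi=e^{i\psi_n}\eta$ and $\xi'=e^{-i\psi_n}\eta'$.
\qed

\subsection{The case of simple zeros}

Let $\nu_0\in\R^m$ be such that the $2m-2$ zeros of $\omega_{\nu_0}$ are simple. This holds outside a
proper algebraic set. For real $\nu$ in a conic neighborhood of $\nu_0$ the zeros $p=p(\nu)$ are
analytic in $\nu$. The critical values
$$
\kappa_p(\nu)=2\psi_\nu(p(\nu))
$$
are real analytic and homogeneous of degree one. (A simple zero on $\partial\Omega$ stays on
$\partial\Omega$, because $J$ permutes the zeros.)

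Suppose that $n_j\in\Z^m$, $\tau_j\to+\infty$, $n_j/\tau_j\to\nu_0$ and $e^{i\kappa_p(n_j)}\to x_p$ for all $p$.
The critical points of a harmonic function have signature zero. Hence the method of stationary
phase ([Ho], \S7.7) gives
\begin{equation}\label{eq:3.3}
\tau_jB_{n_j}(\eta,\eta')\to b_x(\eta,\eta')=\sum_pc_p\,x_p\,\eta(p)\overline{\eta'(p)},\qquad c_p>0,
\end{equation}
uniformly on bounded sets of smooth forms. Here $\eta(p)$ is the coefficient of $\eta$ at $p(\nu_0)$
in a fixed local coordinate. The form $b_x$ is well defined on the quotient
$N_0=N(0)/\C\omega_{\nu_0}$. If all $x_p=1$, it is positive definite there.

\begin{lemma}\label{lma:3.2}
In this situation let $\delta_j\to\delta$ and $C(n_j+\delta_j)\in\F$.

i) If $\delta\notin\Lambda$, then $b_x$ is degenerate on $N(\delta)\times N(-\bar\delta)$.

ii) If $\delta=0$, $\delta_j\ne0$, $\delta_j/|\delta_j|\to\hat\delta$ and $\nu_0\cdot C\hat\delta\ne0$, then $b_x$ is
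degenerate on $N_0\times N_0$.
\end{lemma}

{\bf Proof.}
For large $j$ the spaces $N(\delta_j)$ and $N(-\bar\delta_j)$ have dimension $m-1$. By elliptic
regularity we may assume that their orthonormal bases converge in $C^\infty$. By Lemma \ref{lma:3.1} and
(\ref{eq:3.3}), $b_x$ is degenerate on the pair of limit spaces. This proves i).

In the case ii), integrate (\ref{eq:3.2}) over $X$ and divide by $|\delta_j|$. By (\ref{eq:3.1}) the first
limit space is $\{\omega_\mu:\mu\cdot C\hat\delta=0\}$. The second is the same with $\hat\delta$ conjugated.
Both are complementary to $\C\omega_{\nu_0}$.
\qed

We call $n\in\Z^m$ {\it $\rho$-resonant} for $\nu_0$ if $|n|>1/\rho$, the directions of $n$ and $\nu_0$
differ by less than $\rho$, and $|e^{i\kappa_p(n)}-1|<\rho$ for all $p$. Such $n$ exist for every $\rho$.
Indeed, by Dirichlet's theorem there are $\tau_j\to\infty$ for which $\tau_j\nu_0\to0$ modulo $\Z^m$ and
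$\tau_j\kappa_p(\nu_0)\to0$ modulo $2\pi$, and we take the integer points nearest to $\tau_j\nu_0$.

\begin{lemma}\label{lma:3.3}
For every $\e>0$ there is $\rho>0$ such that, if $n$ is $\rho$-resonant for $\nu_0$, then
$\dim\ker H(Cn)=1$ and
\begin{equation}\label{eq:3.4}
|\nu_0\cdot(\zeta-Cn)|\le\e|\zeta-Cn|\qquad\mbox{for all }\zeta\in\F\mbox{ with }|\zeta-Cn|<\rho .
\end{equation}
\end{lemma}

{\bf Proof.}
For small $\rho$ the rank of $B_n$ on $N(0)$ is at least $m-1$, by (\ref{eq:3.3}). So the first
assertion follows from Lemma \ref{lma:3.1} and (\ref{eq:2.2}). A sequence of counterexamples to
(\ref{eq:3.4}) with $\rho\to0$ would contradict Lemma \ref{lma:3.2} ii), with all $x_p=1$.
\qed

We now choose a convenient set of directions. If $X$ is hyperelliptic, which is always so for $m=2$,
let $\iota$ be the hyperelliptic involution, and let $s=\iota J$. Then $s$ is an antiholomorphic involution,
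and $s^*\omega_j=-\bar\omega_j$. It commutes with $J$, so either $s$ or $\iota$ maps $\Omega$ to itself. In the
second case $w_1\circ\iota=1-w_1$, and $\iota$ would map $\Gamma_1$ onto the union of the $m\ge2$ other boundary
curves. Therefore
\begin{equation}\label{eq:3.5}
s(\Omega)=\Omega,\qquad\psi_\nu\circ s=\psi_\nu,\qquad s^*d\varphi_\nu=-d\varphi_\nu .
\end{equation}

For $\nu=(1,\dots,1)$ the form $\omega_\nu$ has no zeros on $\partial\Omega$, by the Hopf lemma. Hence there is an
open convex cone $\K_0\subset\R^m$ such that for $\nu\in\K_0$:

1) the zeros of $\omega_\nu$ are simple and do not lie on $\partial\Omega$;

2) any $m-1$ of them impose independent conditions on holomorphic forms, provided that, in the
hyperelliptic case, they contain no pair $\{p,\iota p\}$.

\noindent
Property 2) holds outside a proper algebraic set of $\nu$. In the non-hyperelliptic case this is the general position
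theorem ([ACGH], Ch.~III, \S1). In the hyperelliptic case it follows because the canonical image of $X$ is a rational normal
curve. In $\K_0$ we have $\kappa_{Jp}=-\kappa_p$, and in the hyperelliptic case $\kappa_{sp}=\kappa_p$ and
$\kappa_{\iota p}=-\kappa_p$.

\begin{lemma}\label{lma:3.4}
At every point of $\K_0$ we have $\Hess\kappa_p\ne0$. If $\Hess\kappa_p=\Hess\kappa_q$, then either $q=p$, or
$X$ is hyperelliptic and $q=sp$.
\end{lemma}

{\bf Proof.}
Let $r_p(\mu,\mu')$ be the residue of $\omega_\mu\omega_{\mu'}/\omega_\nu$ at $p$. It is a nonzero multiple of
$\omega_\mu(p)\omega_{\mu'}(p)$. Second order perturbation of a nondegenerate critical value gives
$\Hess\kappa_p=-2\im r_p=i(r_p-r_{Jp})$ on real vectors. We regard the last expression as a
bilinear form on $\C^m$.

Suppose that $X$ is not hyperelliptic, so that $m\ge3$. By 2) the forms $r_p$ are pairwise non-proportional.
Hence $\Hess\kappa_p\neq0$. Suppose that $r_p-r_{Jp}=r_q-r_{Jq}$ with $q\ne p$. Then $p,Jp,q,Jq$ are distinct.
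If $m\ge4$, take $\omega_\mu$ vanishing at $Jp$ and $q$, and $\omega_{\mu'}$ vanishing at $Jq$, both nonzero
at $p$. We get $r_p(\mu,\mu')=0$, which is false. If $m=3$, take $\omega_\mu(q)=\omega_{\mu'}(Jq)=0$, again
with both forms nonzero at $p$. For these $\mu,\mu'$ we get $r_p=r_{Jp}$, while the residue theorem gives
$r_p+r_{Jp}=0$. This is the same contradiction.

If $X$ is hyperelliptic, then $r_{\iota p}=-r_p$. By 2) the $m-1$ forms obtained by taking one point from each
pair $\{p,\iota p\}$ are linearly independent. We have $r_p-r_{Jp}=r_p+r_{sp}$, and $sp\ne\iota p$ by 1). So this sum is not
zero, and it determines the unordered pair $\{p,sp\}$.
\qed

The next lemma is a form of Kronecker's theorem.

\begin{lemma}\label{lma:3.5}
Let $f_1,\dots,f_r$ be real analytic in an open convex cone $\K$, let $f_1-f_k$ be nonlinear for every $k>1$, and let
$Q$ be a real $m\times m$ matrix. For $\nu\in\K$ let $G$ be the group of all limits of
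$(e^{i\tau_jf_k(\nu)})_{k=1}^r$ along sequences $\tau_j\to+\infty$ such that $\tau_j\nu$ and $\tau_jQ\nu$ tend to $0$
modulo $\Z^m$. Then for almost every $\nu$ the following holds: if $\sum a_kx_k=0$ for all $x$ in a neighborhood
of the identity in $G$, then $a_1=0$.
\end{lemma}

{\bf Proof.}
Let $\tilde G$ be the closure of the one-parameter subgroup $\tau\mapsto(\tau\nu,\tau Q\nu,e^{i\tau f(\nu)})$ in
$(\R/\Z)^{2m}\times(S^1)^r$. Then $G$ is the kernel of the projection of $\tilde G$ to $(\R/\Z)^{2m}$.
Suppose that the characters $x_1$ and $x_k$ coincide on the identity component of $G$. Then a power of
$x_1/x_k$ is trivial on $G$, and so it comes from a character of $(\R/\Z)^{2m}$. This means that
$(f_1(\nu)-f_k(\nu))/2\pi$ is a rational combination of the coordinates of $\nu$ and $Q\nu$. For $k>1$ such $\nu$ form a
set of measure zero. The sum $\sum a_kx_k$ vanishes on the identity component by analyticity, and the
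orthogonality of characters gives $a_1=0$.
\qed

We can now show that the lattice in (\ref{eq:2.2}) is essentially the only lattice contained in $\F$, even
asymptotically.

\begin{pro}\label{pro:3.1}
Let $\K\subset\K_0$ be an open convex cone, $Q$ an invertible real matrix, and $\delta_0\in\C^m$. Suppose that
$$
C(Qk+\delta_0+\e(k))\in\F
$$
for all large $k\in\Z^m$ with $Qk\in\K$, where $\e(k)\to0$ as $k\to\infty$. Then $Q\Z^m+\delta_0\subset\Lambda$.
Moreover, $\e(k)$ cannot have the form $\epsilon_k(\hat\e+o(1))$ with scalars $\epsilon_k\ne0$ and a fixed vector $\hat\e\neq0$.
\end{pro}

{\bf Proof.}
Fix a point of $\K_0$ and a real linear functional $\ell$ on quadratic forms such that $\ell(\Hess\kappa_p)\ne0$ at
this point for all $p$. Let $I_0$ be the set of $p$ with $\ell(\Hess\kappa_p)>0$. It contains one point of each pair
$\{p,Jp\}$, so it has $m-1$ elements. It contains no pair $\{p,\iota p\}$. Put
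$\kappa_I=\sum_{p\in I}\kappa_p$. For every other set $I$ of $m-1$ zeros we have
$\ell(\Hess(\kappa_{I_0}-\kappa_I))>0$, and so $\kappa_{I_0}-\kappa_I$ is nonlinear.

For a space $N$ of forms with a basis $\eta_1,\dots,\eta_{m-1}$ put $d_I(N)=\det[\eta_a(p)]_{p\in I}$. By the
Cauchy-Binet formula the determinant of $b_x$ on $N\times N'$ equals
\begin{equation}\label{eq:3.6}
\sum_{|I|=m-1}d_I(N)\,\overline{d_I(N')}\,\prod_{p\in I}c_px_p .
\end{equation}
By 2), $d_{I_0}(N_0)\neq0$. The derivative of $p(\nu)$ in the direction $\mu$ is a nonzero multiple of
$\omega_\mu(p)$. So 2) also shows that the holomorphic extension of $\nu\mapsto(p(\nu))_{p\in I_0}$ is a submersion
into $X^{m-1}$. Linearly independent holomorphic sections of a line bundle have a nonzero evaluation
determinant at generic points. Consequently, for each fixed $\delta\notin\Lambda$, we have $d_{I_0}(N(\delta))\ne0$
for almost all $\nu\in\K$.

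Suppose that $\delta=Qk_0+\delta_0\notin\Lambda$ for some $k_0\in\Z^m$. Choose $\nu_0\in\K$ such that $d_{I_0}(N(\delta))$ and
$d_{I_0}(N(-\bar\delta))$ are not zero, and such that Lemma \ref{lma:3.5} applies to the functions $\kappa_I$ and the matrix
$Q^{-1}$. Take any sequence $\tau_j$ as in that lemma, and let $n_j,k_j$ be the integer points nearest to
$\tau_j\nu_0$ and $\tau_jQ^{-1}\nu_0$. Then
$$
Q(k_j+k_0)+\delta_0+\e(k_j+k_0)=n_j+\delta+o(1),\qquad\kappa_p(n_j)=\tau_j\kappa_p(\nu_0)+o(1).
$$
Passing to a subsequence, we obtain from Lemma \ref{lma:3.2} i) that (\ref{eq:3.6}) vanishes for $N=N(\delta)$,
$N'=N(-\bar\delta)$ and $x_p=\lim e^{i\tau_j\kappa_p(\nu_0)}$. By Lemma \ref{lma:3.5} the coefficient with $I=I_0$ is zero,
a contradiction.

Thus $\delta_0\in\Lambda$ and $Q\Z^m\subset\Z^m$. Since $\F$ is invariant under $2\pi i\Z^m$, we may assume that $\delta_0\in\Z^m$.
Suppose that $\e(k)$ has the excluded form. Choose $\nu_0$ for which Lemma \ref{lma:3.5} applies and $\nu_0\cdot C\hat\e\ne0$.
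Take $\tau_j,k_j$ as before, and put $n_j=Qk_j+\delta_0$. Then
$\kappa_p(n_j)=\tau_j\kappa_p(\nu_0)+\delta_0\cdot\nabla\kappa_p(\nu_0)+o(1)$. Lemma \ref{lma:3.2} ii) and Lemma \ref{lma:3.5} now give
$d_{I_0}(N_0)=0$, which is again a contradiction.
\qed

\subsection{The case of multiple zeros}

In the second domain we shall have no control of the direction $\nu_0$. We need the following weaker information,
which is valid in all directions.

\begin{lemma}\label{lma:3.6}
Let $\nu_0\in\R^m\setminus0$, $\tau_j\to+\infty$, $n_j\in\Z^m$ and $n_j-\tau_j\nu_0\to0$. Suppose that
$e^{2i\tau_j\psi_{\nu_0}(p)}\to1$ at every zero $p$ of $\omega_{\nu_0}$. Then there are a point $\delta_*$ and entire functions
$D_j(\delta)$, bounded on each ball uniformly in $j$, such that $D_j(\delta)=0$ whenever $C(n_j+\delta)\in\F$, and
$$
|D_j(\delta_*)|\ge c\,\tau_j^{-2m}\qquad\mbox{for large }j .
$$
\end{lemma}

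{\bf Proof.}
Fix $\delta_*\in i\R^m\setminus\Lambda$. Consider the operator in (\ref{eq:3.2}) from $H^1$ to $L^2$. Add to it $m-1$ linear functionals so
that the resulting operator $E(\delta)$ is invertible at $\delta_*$. The operator function
$\det_3(E(\delta)E(\delta_*)^{-1})\,E(\delta)^{-1}$ is entire [S]. Applying it to the unit vectors of $\C^{m-1}$, we get entire
functions $\eta_a(\delta)\in N(\delta)$, $1\le a\le m-1$, which form a basis at $\delta_*$. Put
$$
D_j(\delta)=\det\big[B_{n_j}(\eta_a(\delta),\eta_b(-\bar\delta))\big].
$$
These functions are entire and locally uniformly bounded. If $C(n_j+\delta)\in\F$ and $\delta\notin\Lambda$, then $D_j(\delta)=0$ by
Lemma \ref{lma:3.1}. The same holds for $\delta\in\Lambda$ by continuity, since a hypersurface in $\C^m$, $m\ge2$, has no isolated points.
Since $-\bar\delta_*=\delta_*$, it remains to prove that
\begin{equation}\label{eq:3.7}
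\re B_{n_j}(\eta,\eta)\ge c\,\tau_j^{-2}\|\eta\|^2,\qquad\eta\in N(\delta_*).
\end{equation}

Write $\tau=\tau_j$. The complement of a neighborhood of the zeros contributes $O(\tau^{-\infty})\|\eta\|^2$.
Near a zero $p$ of order $d-1$ choose a coordinate $y$ with $2\omega_{\nu_0}=d(y^d)$. Then
$e^{2i\psi_{n_j}}=a_je^{i\tau\im y^d}$, where $a_j\to1$ in $C^\infty$. Also $\eta=h(y)\sum_kf_{p,k}y^k\,dy$, where
$h$ is a fixed smooth function with $h(0)=1$. Put
$$
|\eta|_\tau^2=\sum_p\sum_{k=0}^{d-2}|f_{p,k}|^2\tau^{-(2k+2)/d},\qquad d=d(p).
$$
If $|\eta|_\tau=0$, then $\eta/\omega_{\nu_0}$ is a smooth solution of $\db f+\frac12\omega^*_{\delta_*}f=0$, and so $\eta=0$.
Since $(k+1)/d<1$, it follows that
\begin{equation}\label{eq:3.8}
\tau^{-1}\|\eta\|=o(|\eta|_\tau).
\end{equation}

The integral of $e^{i\tau\im y^d}$ against a compactly supported smooth amplitude vanishing to order $l$ at the origin is $O(\tau^{-(l+2)/d})$.
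To see this, estimate the part $|y|\le\tau^{-1/d}$ directly and integrate by parts in the rest. By scaling, the integral
with the amplitude $y^k\bar y^{\,l}$, cut off away from the origin, equals $\tau^{-(k+l+2)/d}(c_{kl}+o(1))$, where $c_{kl}$ is
the oscillatory integral of $y^k\bar y^{\,l}e^{i\im y^d}$ over the plane. Let $k,l\le d-2$. Rotation by a $d$-th root of unity shows that
$c_{kl}=0$ for $k\ne l$. The substitution $y\mapsto y^d$ shows that $c_{kk}$ is a positive multiple of the Fourier transform of
$|x|^{a-2}$, $a=(2k+2)/d$, at a unit vector of $\R^2$. This is positive because $0<a<2$.

The part $\sum_{k\ge d-1}f_{p,k}y^k$ of $\eta$ contributes $O(\tau^{-1}\|\eta\|\,|\eta|_\tau+\tau^{-2}\|\eta\|^2)$. The factor
$a_j|h|^2-1$ contributes $o(|\eta|_\tau^2)$. Hence, by (\ref{eq:3.8}),
$$
B_{n_j}(\eta,\eta)=\sum_p\sum_{k=0}^{d-2}c_{kk}|f_{p,k}|^2\tau^{-(2k+2)/d}+o(|\eta|_\tau^2).
$$
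Together with (\ref{eq:3.8}) this gives (\ref{eq:3.7}).
\qed

\subsection{The dominant components}

Let $Y$ be a dominant component of $\RR$. We prove the first assertion of Proposition \ref{pro:2.2} in four steps.

{\bf Step 1.} {\it The projection of $Y$ to the second factor is generically finite.}

Otherwise, through a generic point of $T$ there passes a curve on which all $P_\chi$ are constant. Then there is a vector field
$V(\zeta)\not\equiv0$, whose components are Laurent polynomials in $z$, such that $V\cdot\nabla P_\chi=0$ for all $\chi$. By
Proposition \ref{pro:2.1} with $\Omega'=\Omega$, its flow preserves $\F$. In some open subcone of $\K_0$ one monomial dominates:
$V(C\nu)=e^{b\cdot C\nu}(V_0+o(1))$ with $V_0\ne0$. Let $\nu_0$ be in this subcone, and apply (\ref{eq:3.4}) to the integral curves
through the points $Cn$, where $n$ is $\rho$-resonant for $\nu_0$ and $\rho\to0$. We get $\nu_0\cdot V_0=0$. Since $\nu_0$ ranges over an open set, this is a contradiction.

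Thus $\dim Y=m$, and both projections of $Y$ are dominant and generically finite.

{\bf Step 2.} {\it The expansion at infinity.}

Outside the zero set of a Laurent polynomial $R$ the first projection is a finite unramified covering. Each of the
functions $z'_1,\dots,z'_m$ and $\det(\partial\zeta'/\partial\zeta)$ on $Y$ satisfies a polynomial equation whose coefficients are Laurent
polynomials in $z$, the first and the last being nonzero. Choose an open convex cone $\K\subset\K_0$ such that $R$ and all these first and last
coefficients have a dominating monomial when $\re\zeta\to\infty$ in $C\K$. On the tube $\{\re\zeta\in C(\nu_1+\K)\}$, with $\nu_1\in\K$ large,
we then have a holomorphic branch $\zeta'=\sigma(\zeta)$ of $Y$, and
\begin{equation}\label{eq:3.9}
|\re\sigma(\zeta)|+\big|\log|\det d\sigma(\zeta)|\big|=O(|\re\zeta|).
\end{equation}
The function $e^{\sigma}$ is periodic under $2\pi iq\Z^m$ for some integer $q\geq1$. Hence $\sigma(\zeta)-M\zeta$ has the same periods for some rational
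matrix $M$, and it expands in a series $\sum g_be^{b\cdot\zeta}$, $b\in q^{-1}\Z^m$. Computing the Fourier coefficients of $\re\sigma$ and using
(\ref{eq:3.9}), we find that $g_b=0$ unless $b\cdot C\nu\le0$ for all $\nu\in\K$. For a generic $\nu\in\K$ one nonconstant term of the series, if there is any, is larger than all the others.
After shrinking $\K$ we therefore have
\begin{equation}\label{eq:3.10}
\sigma(\zeta)=M\zeta+\gamma+g(\zeta),\qquad g\equiv0\quad\mbox{or}\quad g(\zeta)=e^{b\cdot\zeta}(g_b+o(1)),
\end{equation}
where $g_b\ne0$, and $e^{b\cdot\zeta}$ decays exponentially as $\re\zeta\to\infty$ in $C\K$.

{\bf Step 3.} {\it The matrix $M$ is invertible.}

If $M=0$, then by Proposition \ref{pro:2.1} the heat trace (\ref{eq:2.3}) is bounded in the tube. This is impossible, since $Z_h>0$.
Suppose that $M\neq0$ and $Mv=0$ for some $v\in q\Z^m\setminus0$. Choose $\nu_0\in\K$ such that $\nu_0\cdot v\ne0$ and
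$\nu_0'=C'^{-1}MC\nu_0\ne0$. By Dirichlet's theorem there is a sequence $\tau\to\infty$ along which Lemma \ref{lma:3.6} applies to $\Omega'$ and
$\nu_0'$, and also $\tau\nu_0\to0$ modulo $\Z^m$ and $\tau\kappa_p(\nu_0)\to0$ modulo $2\pi$. Let $n'$ and $D$ be the integer points and the
functions from that lemma. For $y$ in a small fixed ball $\mathcal B\subset\C^m$ centered at $0$, and for $\theta\in\C$ with $|\re\theta|\le2c\tau$, where $c$ is small, put
$$
F(y,\theta)=D\big(C'^{-1}\sigma(\tau C\nu_0+y+\theta v)-n'\big).
$$
By (\ref{eq:3.10}) the argument of $D$ stays in a fixed ball. Thus $F$ is holomorphic, uniformly bounded and $2\pi i$-periodic in $\theta$.
By Proposition \ref{pro:2.1} it vanishes when $\tau C\nu_0+y+\theta v\in\F$. We shall count its zeros in two ways.

Cartan's estimate for the minimum modulus ([L], Lecture 11), applied on the complex lines through $\delta_*$, shows that in any fixed ball the set
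$\{|D|<e^{-u}\}$ has measure $O(e^{-c_1u/\log\tau})$. For fixed $\theta$, the map from $y$ to the argument of $D$ has generic fibres of bounded cardinality,
and by (\ref{eq:3.9}) its real Jacobian is at least $e^{-c_2\tau}$. Hence the set of $y\in\mathcal B$ where $|F|<e^{-u}$ has measure
$O(e^{c_2\tau-c_1u/\log\tau})$. It follows that the mean value $h(t)$ of $\log|F(y,t+i\vartheta)|$ over $y\in\mathcal B$, $\vartheta\in[0,2\pi]$
satisfies $|h(t)|=O(\tau\log\tau)$ for $|t|\le2c\tau$. The function $h$ is convex, so its slope is $O(\log\tau)$ for $|t|\le c\tau$. By Jensen's formula,
\begin{equation}\label{eq:3.11}
\begin{array}{l}
\mbox{the mean over $y$ of the number of zeros of $F(y,\cdot)$}\\
\mbox{in $|\re\theta|< c\tau$, per period, is $O(\log\tau)$.}
\end{array}
\end{equation}

On the other hand, take $\rho$ from Lemma \ref{lma:3.3} with $\e=|\nu_0\cdot v|/(4|v|)$, and take $r<1/2$ with $r|v|<\rho/2$. By (\ref{eq:3.4}) there is
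$\rho_1>0$ such that, for $\rho$-resonant $n$ and $|y_1|\le\rho_1$, the circle $\{Cn+y_1+\theta v:|\theta|=r\}$ does not meet $\F$. For $y_1=0$ the center of this circle lies in $\F$.
By the argument principle, the disk bounded by the circle meets $\F$ for every $|y_1|\le\rho_1$. We may assume that the radius of $\mathcal B$ is less than $\rho_1/2$.

Let $\xi=C^{-1}v$. Consider the positive integers $l$ for which $l\xi$ is close to $\Z^m$ and all $l\xi\cdot\nabla\kappa_p(\nu_0)$ are close to $2\pi\Z$, with a fixed small tolerance.
They have positive lower density. For such $l\le\tau^{1/3}$ let $n$ be the integer point nearest to $\tau\nu_0+l\xi$. By homogeneity,
$$
\kappa_p(\tau\nu_0+l\xi)=\tau\kappa_p(\nu_0)+l\xi\cdot\nabla\kappa_p(\nu_0)+O(l^2/\tau).
$$
So, if the tolerance is small and $\tau$ is large, then $n$ is $\rho$-resonant and $|\tau C\nu_0+lv-Cn|<\rho_1/2$. Therefore, for every $y\in\mathcal B$, the function $F(y,\cdot)$ has
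a zero in the disk $|\theta-l|<r$. This gives at least $c_3\tau^{1/3}$ zeros and contradicts (\ref{eq:3.11}).

{\bf Step 4.} {\it The branch $\sigma$ is linear.}

Since $M$ is invertible and $g$, $dg$ are small, the contraction principle solves $\sigma(\zeta)=C'k$ for all large $k\in\Z^m$ such that $Qk$ lies in a smaller cone, where
$Q=C^{-1}M^{-1}C'$. We have $C'k\in\F'$ by (\ref{eq:2.2}), and hence
$$
\zeta=C\big(Qk-C^{-1}M^{-1}\gamma-C^{-1}M^{-1}g(\zeta)\big)\in\F .
$$
The last assertion of Proposition \ref{pro:3.1} excludes the second possibility in (\ref{eq:3.10}). Thus $g\equiv0$. By analytic continuation
$(e^\zeta,e^{M\zeta+\gamma})\in Y$ for all $\zeta$, and (\ref{eq:2.3}) gives
$$
\sum_hZ_h(t)e^{h\cdot\zeta}=\sum_kZ'_k(t)e^{k\cdot\gamma}e^{(M^Tk)\cdot\zeta}.
$$
All coefficients are nonzero, so $M^T\Z^m=\Z^m$. Since $Z_h$ and $Z'_k$ are positive and even in the index, $e^{k\cdot\gamma}=1$ for all $k$.
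As $Y$ is irreducible of dimension $m$, we conclude that $Y=\{(e^\zeta,e^{M\zeta})\}$ with $M\in GL_m(\Z)$.
\qed

{\bf Remark 3.1.} By Hilbert's basis theorem, finitely many $P_\chi$ define $\RR$. So in Theorem \ref{theo:1.2} it is enough to assume that the
wave traces $\sum\cos(t\sqrt{\lambda_j})$ coincide on a finite interval $|t|<L$, where $L$ depends only on the two domains.

\section{The proof of the congruence of the domains}

We now know that $H(\zeta)$ and $H'(M\zeta)$ have the same eigenvalues for all $\zeta\in\C^m$. Apply Proposition \ref{pro:3.1}, with $\delta_0=0$ and $\e(k)=0$, to
each of the two domains. It shows that the matrix $W=C'^{-1}MC$ and its inverse are integral.

Suppose that $\dim\ker H(Cn)=1$. The function $\sin\psi_n$ is then a null vector both of $H(Cn)$ and of its adjoint $H(-Cn)$. Hence zero is an algebraically simple
eigenvalue, and it extends to a holomorphic eigenvalue $\lambda(\zeta)$ near $Cn$. Differentiating the form
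$\int(\nabla+\nabla\varphi_\nu)v\cdot(\nabla-\nabla\varphi_\nu)v\,dx$ in $\nu$, at $v=\sin\psi_n$, we get
$$
(C\mu\cdot\nabla\lambda)\int_\Omega\sin^2\psi_n\,dx=-2\int_\Omega\sin^2\psi_n\,\nabla\psi_n\cdot\nabla\psi_\mu\,dx=-\pi\,n\cdot C\mu .
$$
In the last equality we used that $\int\nabla(\sin2\psi_n)\cdot\nabla\psi_\mu\,dx=0$, since $\psi_\mu$ is harmonic and $\sin2\psi_n=0$ on $\partial\Omega$.
If also $\dim\ker H'(C'Wn)=1$, then $\lambda(\zeta)=\lambda'(M\zeta)$, and therefore
\begin{equation}\label{eq:4.1}
\frac{n}{\int_\Omega\sin^2\psi_n\,dx}=\frac{M^TWn}{\int_{\Omega'}\sin^2\psi'_{Wn}\,dx}.
\end{equation}
Let $\nu_0\in\Z^m$ be such that $\omega_{\nu_0}$ and $\omega'_{W\nu_0}$ have simple zeros. By Dirichlet's theorem and Lemma \ref{lma:3.3}, (\ref{eq:4.1}) holds for some multiple $n$ of $\nu_0$.
Such $\nu_0$ are Zariski dense, so $M^TW$ is a positive multiple of the identity. Its determinant is $\pm1$. Hence
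\begin{equation}\label{eq:4.2}
W=(M^T)^{-1},\qquad C'W=MC .
\end{equation}

We use the Torelli theorem in the following form ([M], Theorem 12.1): if $u$ is an isomorphism of the canonically polarized Jacobians of two compact Riemann surfaces of genus at
least two, then $u$ or $-u$ is induced by an isomorphism of the surfaces.

\begin{pro}\label{pro:4.1}
There is a conformal or anticonformal diffeomorphism $f:\overline\Omega\to\overline{\Omega'}$ such that $f^*d\varphi'_{W\nu}=\pm d\varphi_\nu$, with a sign independent of $\nu$, and
$\sin^2\psi'_{Wn}\circ f=\sin^2\psi_n$ for all $n\in\Z^m$.
\end{pro}

{\bf Proof.}
Map the cohomology class of $X$ with periods $(a,b)$ to the class of $X'$ with periods $(Ma,Wb)$. By (\ref{eq:4.2}) this is an integral symplectic isomorphism taking $\omega_\nu$ to $\omega'_{W\nu}$.
So there is an isomorphism $\Phi:X\to X'$ with $\Phi^*\omega'_{W\nu}=\pm\omega_\nu$. By (\ref{eq:3.1}), $J'\Phi J$ acts on holomorphic forms in the same way as $\Phi$. Since $m\ge2$, it follows that $J'\Phi J=\Phi$.
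Thus $\Phi(\Omega)$ is $\Omega'$ or $J'\Omega'$, and we take $f=\Phi$ or $f=J'\Phi$. Finally, $\psi'_{Wn}\circ f$ differs from $\pm\psi_n$ by a constant, and the boundary values show that this constant lies in $\pi\Z$.
\qed

It remains to show that $f$ may be chosen to be an isometry. Let $|f'|$ denote the conformal factor of $f$, and put $U=1-|f'|^2$. In the hyperelliptic case put instead
$$
U=1+|s'|^2-|f'|^2-|(f\circ s)'|^2 ,
$$
so that the measure $U\,dx$ is invariant under $s$. The function $U$ is smooth in $\overline\Omega$ and real analytic in $\Omega$. The kernels of $H(Cn)$ and $H'(C'Wn)$ correspond to each other under $f$,
up to a replacement of one operator by its adjoint, so they have the same dimension. By (\ref{eq:4.1}), (\ref{eq:4.2}) and (\ref{eq:3.5}),
\begin{equation}\label{eq:4.3}
\int_\Omega U\sin^2\psi_n\,dx=0\qquad\mbox{whenever }\dim\ker H(Cn)=1 .
\end{equation}

\begin{pro}\label{pro:4.2}
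$U\equiv0$.
\end{pro}

{\bf Proof.}
Let $n\to\infty$ in a closed subcone of $\K_0$, and let $\hat n=n/|n|$. On $\partial\Omega$ we have $e^{2i\psi_n}=1$, and the normal derivative of $\psi_{\hat n}$ does not vanish. Stationary phase in the interior and integration by
parts at the boundary give an asymptotic expansion
$$
\int_\Omega U\sin^2\psi_n\,dx\sim\sum_{k\ge0}|n|^{-k}\Big(a_k(\hat n)+\sum_pa_{p,k}(\hat n)e^{i\kappa_p(n)}\Big)
$$
with continuous coefficients. In the hyperelliptic case $a_{sp,k}=a_{p,k}$, and we combine these two terms.

We claim that all the coefficients vanish in $\K_0$. Suppose that this is known for the orders less than $k$. Let $\nu_0\in\K_0$, let $\tau_j\nu_0\to0$ modulo $\Z^m$, and let
$e^{i\tau_j\kappa_p(\nu_0)}\to x_p$, with all $x_p$ close to 1. By Lemma \ref{lma:3.3}, (\ref{eq:4.3}) holds at the integer points nearest to $\tau_j\nu_0$. Hence
$a_k(\hat\nu_0)+\sum a_{p,k}(\hat\nu_0)x_p=0$. By Lemma \ref{lma:3.4} we can apply Lemma \ref{lma:3.5} to the function $0$ and the distinct functions $\kappa_p$, taking any one of them as $f_1$.
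So the coefficients of order $k$ vanish for almost all $\nu_0$, and by continuity for all. This proves the claim.

Fix a zero $p=p(\nu)\in\Omega$. Suppose first that $X$ is not hyperelliptic, or that $sp\ne p$. Then the evaluations of holomorphic forms at $p$ and $Jp$ are independent. Equivalently, $\omega_\mu(p)$ takes all complex
values for real $\mu$. Hence the points $p(\nu)$ fill an open set. The coefficient $a_{p,1}$ is a nonzero multiple of $U(p)$, so $U\equiv0$ by analyticity.

Suppose now that $sp=p$. Then the points $p(\nu)$ fill an arc of the fixed curve of $s$. Choose a holomorphic coordinate $y_1+iy_2$ in which $s$ is the complex conjugation. If $U\not\equiv0$, the density of $U\,dx$ has
the form $y_2^{2l}u(y)$, with $u$ analytic and not identically zero on the arc. Choose $\nu$ such that $u(p(\nu))\ne0$. The phase $\psi_\nu$ is even in $y_2$, so its Hessian at $p$ is diagonal. Then $a_{p,l+1}(\hat\nu)$ is a
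nonzero multiple of $u(p)$, which contradicts the claim.
\qed

{\bf Proof of Proposition \ref{pro:2.2}.}
The first assertion was proven in \S3. If $X$ is not hyperelliptic, then $|f'|=1$, and $f$ is an isometry.

Let $X$ be hyperelliptic, and identify $\R^2$ with $\C$. After a reflection of $\Omega'$ we may assume that $f$ is holomorphic. The functions $s_1=\bar s$ and $f_1=\overline{f\circ s}$ are holomorphic too, and $U\equiv0$ means that
\begin{equation}\label{eq:4.4}
1+|s_1'|^2=|f'|^2+|f_1'|^2 .
\end{equation}
Polarization gives
$1+s_1'(x)\overline{s_1'(y)}=f'(x)\overline{f'(y)}+f_1'(x)\overline{f_1'(y)}$ for all $x,y\in\Omega$. So the pairs $1,s_1'$ and $f',f_1'$ span the same space of functions. Thus $f=ax+bs_1+\mbox{const}$, and then
$f_1=\bar bx+\bar as_1+\mbox{const}$.

If $s_1'$ is constant, then the involution $s$ is an isometry and $|f_1'|=|f'|$ is constant. So $|f'|=1$ by (\ref{eq:4.4}). If $s_1'$ is not constant, then comparing coefficients in the polarized identity gives $|a|^2+|b|^2=1$ and $a\bar b=0$.
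Hence either $f$ or $f\circ s$ is an isometry. By (\ref{eq:3.5}), replacing $f$ by $f\circ s$ changes only the sign in Proposition \ref{pro:4.1}.

In all cases we have obtained a Euclidean isometry of $\Omega$ onto $\Omega'$ that pulls back the potential with fluxes $M\alpha$ to the potential with fluxes $\pm\alpha$. An isometry maps obstacles to obstacles, and it either preserves the orientations of all $\Gamma_j$ or reverses all of them.
This is b).
\qed

Theorems \ref{theo:1.1} and \ref{theo:1.2} are proven.

{\bf Remark 4.1.} One can apply Theorem \ref{theo:1.2} to countably many domains $\Omega'$ at once. For almost every $\alpha$ the spectrum then distinguishes $\Omega$ from all members of a given countable family that are not congruent to it.
Our argument does not give one null set that serves all smooth $\Omega'$.

\end{document}
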